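\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Gs}{G_{\mathrm{sc}}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\tL}{\widetilde{\Lambda}}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
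\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Transparent webs and Langlands duality]{Transparent webs and Langlands duality for skein modules in all Lie types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Langlands duality conjecture of Ben-Zvi, Gunningham, Jordan and Safronov: the generic skein modules of a closed oriented 3-manifold for a semisimple group and for its dual have the same dimension. This includes the dual pairs of types $B$ and $C$, where a failure had been predicted. We construct transparent operators by raising webs to irrational powers, and we identify them with webs for the dual group. We then show that the resulting bimodule exchanges the two skein modules of a handlebody.
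\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Skein modules turn the representation theory of a quantum group into invariants of 3-manifolds. For a connected semisimple group $G$, the skein module $\Sk_{G,q}(M)$ is spanned by ribbon graphs in $M$ colored by $\mathrm{Rep}_q(G)$, modulo the relations that hold inside a ball. Gunningham, Jordan and Safronov \cite{GJS} proved that it is finite dimensional when $M$ is closed and $q$ is generic. With Ben-Zvi, they conjectured that the dimension is unchanged when $G$ is replaced by its Langlands dual group $\tG$ \cite[Conjecture 1.1]{Jor}.

The evidence in \cite{Jor} consists of special families in type $A$ for which both dimensions can be computed. The conjecture is most striking in types $B$ and $C$, where the two skein theories come from different Lie algebras, and there it has been doubted. From a conjectural description of skein modules in gauge theory, Pei \cite{Pei} predicted that the dimensions often differ outside type $A$, already for the 3-torus, and in particular for these dual pairs. For $\mathrm{SL}_2$, Park \cite{Park} has proposed that the duality comes from a modular cocycle; see also \cite{GW}.

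In this paper we prove the conjecture for every $G$ and every $M$. Our construction resembles transparency. At a root of unity, threading a knot by a suitable polynomial gives a skein that passes freely through all others \cite{BW,Le}. Higgins, Silva, Somers, Stephens, Sundar and Wokhlu \cite{HS} derive this for $\mathrm{PGL}_2$ from the identity
\[
P_n(z^*)-P_n(z_*)=(q^{2n}-q^{-2n})(u^n-u^{-n})
\]
in the annulus. Here $z^*$ and $z_*$ are the core loop passing under and over a radial strand, $u$ is the twist, and $P_n$ raises the eigenvalues of the holonomy to the $n$th power. They deduce that no nonconstant polynomial is transparent at generic $q$. However, for $q$ on the unit circle the equation $q^{4n}=1$ always has positive \emph{real} solutions $n$. We represent webs by positive operators and raise them to irrational powers. The operators obtained in this way are transparent up to controlled phases, and they turn out to be the webs of the dual group.

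\subsection{Main results.}

Our first result is the conjecture itself.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro}
Let $G$ be a connected complex semisimple group and let $M$ be a closed oriented 3-manifold. If $q$ and $\tilde q$ are transcendental, then
\[
\dim\Sk_{G,q}(M)=\dim\Sk_{\tG,\tilde q}(M).
\]
\end{theorem}

In particular, the discrepancies predicted in \cite{Pei} do not occur for these skein modules.

\begin{corollary}
For every $r\geq1$ and every closed oriented $M$, at generic parameters,
\[
\dim\Sk_{\mathrm{Sp}_{2r}}(M)=\dim\Sk_{\mathrm{SO}_{2r+1}}(M),\qquad
\dim\Sk_{\mathrm{Spin}_{2r+1}}(M)=\dim\Sk_{\mathrm{PSp}_{2r}}(M).
\]
\end{corollary}

We compute neither side. Let $\Sigma$ be a Heegaard surface of genus $g$ with a disk removed, and let $A_G$ be its internal skein algebra. A handlebody $H$ gives a left module $N_G(H)$ and a right module $N_G^r(H)$. From a spin structure on $\Sigma$ we construct a space $\cD$ on which both $A_G$ and its dual counterpart $\tA_{\tG}$ act. Theorem \ref{thm:intro} follows formally from the next result.

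\begin{theorem}[Theorem \ref{thm:handlebody}]
If $g\geq2$ is even and the spin structure extends over $H$, then $\Tor_i^{A_G}(N_G^r(H),\cD)$ is isomorphic to $\tN_{\tG}(H)$ for $i=g\dim G$, and is zero for all other $i$.
\end{theorem}

Commuting real powers are the modular double of Faddeev \cite{Fad}. The space $\cD$ is a variant of the distribution space of Fock and Goncharov \cite{FG09}. Goncharov and Shen \cite{GS} constructed the cluster structures that we use, and they suggested viewing the associated Schwartz space as a kernel for a quantum Langlands correspondence. What we add is the link with skein theory in all types, a localization principle for $\cD$ (Lemma \ref{lem:loc}), and the computation for handlebodies. We prove the analytic properties of $\cD$ that we need.

Along the way, we embed the internal skein algebra in a quantum upper cluster algebra (Theorem \ref{thm:cluster}). This follows the pattern of \cite{Mul,LY} for $\mathrm{SL}_2$ and \cite{CHW} for $\mathrm{SL}_n$; see also \cite{JLSS}. The symmetric triangulations of Section \ref{sec:handle} are modeled on the symplectic double \cite{FG16}.

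\section{Preliminaries}

Let $\g$ be a complex semisimple Lie algebra with simple roots $\alpha_i$, fundamental weights $\varpi_i$, root lattice $Q$ and weight lattice $P$. We write $V_\lambda$ for the simple module of highest weight $\lambda$, and $\lambda^*=-w_0\lambda$. Fix a positive definite Weyl-invariant form with rational values on $P$, and put $d_i=(\alpha_i,\alpha_i)/2$. Let $\Gs$ be the simply connected group, and let $G$ have character lattice $X$.

Objects attached to the dual group carry a tilde. We place the dual root datum in the same Euclidean space:
\[
\tilde\alpha_i=\alpha_i/d_i,\qquad \tilde\varpi_i=\varpi_i/d_i,\qquad \tilde d_i=1/d_i,\qquad \widetilde X=\{\mu:(\mu,X)\subset\Z\}.
\]
This accounts for the lacing number in \cite{Jor}, one simple factor at a time. We use the standard ribbon structure, and a parameter $q$ always comes with compatible rational powers. Any two transcendental parameters are related by an automorphism of $\C$, so they give the same dimension. Reversing the orientation of $M$ amounts to inverting $q$, so it does not change the dimension either.

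Let $\Sigma$ be an oriented surface of genus $g\geq2$ with one boundary circle, and put $n=g\dim G$. Fix an interval in $\partial\Sigma$, called the gate. Mapping classes fix $\partial\Sigma$ pointwise.

\begin{definition}
A \emph{web} is a $\mathrm{Rep}_q(\Gs)$-colored ribbon graph in $\Sigma\times[0,1]$ whose free ends lie in a row on the gate, together with a \emph{state}, which is a vector in the tensor product of the colors of the ends. The \emph{internal skein algebra} $A$ is spanned by webs, modulo skein relations and the rule that a coupon next to the gate can be absorbed into the state. The product stacks the first web above the second and puts its ends on the left.

If a handlebody $H$ bounds the closed surface obtained by capping off $\Sigma$, attaching $H$ below or above gives a left module $N(H)$ or a right module $N^r(H)$.
\end{definition}

The weight $\wt$ of the state and the homology class $[\,\cdot\,]$ of the graph grade $A$ by
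\[
\Gamma=Q\oplus H_1(\Sigma;P/Q).
\]
Likewise $N(H)$ and $N^r(H)$ are graded by $Q\oplus H_1(H;P/Q)$. Let $A_G$, $N_G(H)$ and $N_G^r(H)$ be the parts whose homology classes have coefficients in $X/Q$.

\begin{proposition}[\cite{GJS}; see also \cite{BBJ,BJ}]\label{prop:GJS}
Let $l_1,m_1,\dots,l_g,m_g$ be standard loops based at the gate, with the $m_j$ bounding disks in $H$. Suppose that $q$ is not a root of unity.
\begin{enumerate}[(a)]
\item Coloring each loop gives a homomorphism from the reflection equation algebra $\cO=\bigoplus V_\lambda^*\otimes V_\lambda$ to $A$, and multiplication gives a linear isomorphism $\cO^{\otimes2g}\cong A$. The algebra $A$ is the braided tensor product of the subalgebras of its $g$ handles. The matrices $\mathsf L,\mathsf M$ of $l_j,m_j$ in any two representations are invertible, and
\begin{equation}\label{eq:handle}
R_{21}\mathsf M_1R_{12}\,\mathsf L_2=\mathsf L_2\,R_{21}\mathsf M_1R_{21}^{-1}.
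\end{equation}
\item The modules $N(H)$ and $N^r(H)$ are generated by the empty web $\varnothing$, subject to the relations $\mathsf M=1$ on $\varnothing$ for every $m_j$. The loops $l_j$ identify each of them with $\cO^{\otimes g}$. The modules $N_G(H)$ and $N_G^r(H)$ are generated by $\varnothing$ over $A_G$.
\item If $M$ has a Heegaard splitting with $H_1$ above and $H_2$ below, then
\[
\Sk_{G,q}(M)\cong N_G^r(H_1)\otimes_{A_G}N_G(H_2).
\]
\end{enumerate}
\end{proposition}

These objects are also defined over $\C[[h]]$, with $q=e^h$. There $A$ and $N(H)$ are free, and they reduce modulo $h$ to the coordinate rings of $\Hom(\pi_1\Sigma,\Gs)$ and $\Hom(\pi_1H,\Gs)$. In particular, $A$ is a domain. In Sections \ref{sec:polygon} and \ref{sec:surface} we work over an algebraic closure of $\C((h))$. The conclusions transfer to any transcendental $q\in\C$, because some isomorphism of that field with $\C$ takes $e^{rh}$ to $q^r$ for all rational $r$.

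We will use quantum cluster algebras in the following normalization.

\begin{definition}
A \emph{seed} $c$ consists of a lattice $\Lambda$ with basis $e_j$, a rational skew form $\Omega$, positive rational multipliers $d_j$, and a vector $y_k=\sum_jb_{jk}e_j\in\Lambda$ for each mutable index $k$, such that
\begin{equation}\label{eq:compatible}
\Omega(y_k,e_j)=d_k\delta_{kj}.
\end{equation}
Its quantum torus $\T_c$ has product $x^\lambda x^\mu=q^{\Omega(\lambda,\mu)}x^{\lambda+\mu}$, and its variables are $x_j=x^{e_j}$. Mutation at $k$ replaces $x_k$ by
\[
x_k'=x^{v_k}+x^{v_k+y_k},\qquad v_k=-e_k+\sum_j\max(-b_{jk},0)\,e_j.
\]
The new form is $\Omega$ written in the basis in which $v_k$ replaces $e_k$. The \emph{upper cluster algebra} $\cU$ is the intersection of the tori of all seeds reached by mutation.

Two seeds with the same indices are \emph{dual} if $\tilde d_j=1/d_j$, and the identification $\tilde e_j=e_j/d_j$ of $\tL\otimes\R$ with $\Lambda\otimes\R$ gives $\widetilde\Omega=\Omega$ and $\tilde y_k=y_k/d_k$.
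\end{definition}

For dual seeds we have $\tilde v_k=v_k/d_k$, and mutation preserves duality. By \cite{BZ}, the algebra $\cU$ contains every cluster variable, and it is the intersection of $\T_c$ with the tori of the seeds adjacent to $c$. Cluster variables are polynomial in the frozen variables, and their Laurent expansions have leading coefficient $1$ and specialize to the classical ones \cite[Section 2.1]{QY}. Since $x_k^{-1}$ does not lie in the mutated torus, we also have the following test:
\begin{equation}\label{eq:test}
\text{if } x^\lambda+\kappa x^{\lambda+y_k}\in\cU \text{ and the coefficient of $e_k$ in $\lambda$ is $-1$, then }\kappa=1.
\end{equation}

\section{Webs on Polygons}\label{sec:polygon}

This section studies webs on triangles and quadrilaterals, in preparation for cutting $\Sigma$ into triangles.

Choose highest and lowest vectors $\xi_\lambda^\pm\in V_\lambda$ so that the Cartan embedding $V_{\lambda+\mu}\to V_\lambda\otimes V_\mu$ sends $\xi^\pm_{\lambda+\mu}$ to $\xi^\pm_\lambda\otimes\xi^\pm_\mu$. Since the $R$-matrix is triangular, we can fix conventions so that a crossing at the gate acts by a scalar times the flip whenever the upper state is lowest or the lower state is highest. The scalar is $q^{\pm(\nu,\nu')}$, where $\nu,\nu'$ are the two weights.

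Call a web \emph{extremal} if its state is a product of highest vectors followed by lowest vectors. We regard the former as attached to the left endpoint $p$ of the gate, and the latter to the right endpoint $p'$. The product of two extremal webs is a power of $q$ times their superposition. If their diagrams are disjoint, it follows that
\begin{equation}\label{eq:commute}
ww'=q^{\pm\sum_{a,a'}\sgn(a,a')(\wt a,\wt a')}\,w'w.
\end{equation}
Here $a,a'$ run over the ends of $w,w'$, the sign $\sgn(a,a')$ records their order on the gate, and the overall sign depends only on conventions.

\begin{definition}
The algebra of the $k$-gon is
\[
\cP_k=\bigoplus_{\lambda_1,\dots,\lambda_k}\Hom(V_{\lambda_1}\otimes\dots\otimes V_{\lambda_k},\mathbf 1).
\]
It is graded by the \emph{corner weights} $\lambda_a$. Its \emph{Cartan product} stacks two diagrams and merges the two strands at each corner by the Cartan embedding.
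\end{definition}

An ideal $k$-gon $\Pi$ in $(\Sigma,p,p')$ gives a map $\iota_\Pi:\cP_k\to A$, by drawing a coupon in $\Pi$ with extremal states at the corners. It is multiplicative up to a power of $q$ whose exponent is bilinear in the corner weights.

\begin{lemma}\label{lem:ev}
Evaluation at $\xi_\lambda^+\otimes\xi_\mu^-$ embeds $\Hom(V_\lambda\otimes V_\mu,V)$ in the weight space $V[\lambda+w_0\mu]$. It is bijective if $\lambda$ and $\mu$ are sufficiently dominant relative to $V$. It takes Cartan products to tensor products of vectors, up to a power of $q$.
\end{lemma}

\begin{proof}
The first two statements are the presentation of $V_\lambda\otimes V_\mu$ as a cyclic module \cite[Section 23.3]{Lus}. The only crossing in the Cartan product has a lowest upper state and a highest lower state.
\end{proof}

\begin{definition}\label{def:lines}
A \emph{decoration} of a triangle consists of a corner, called the apex, and a reduced word $(i_1,\dots,i_\ell)$ for $w_0$. For $0\leq k\leq\ell$, write $\gamma=s_{i_1}\cdots s_{i_k}\varpi_i$ as $\gamma_+-\gamma_-$, with $\gamma_\pm$ dominant and of disjoint support. With the apex listed last, the graded pieces of $\cP_3$ of weights
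\[
(\gamma_+,\gamma_-^*,\varpi_i^*)\qquad\text{and}\qquad(\varpi_i,\varpi_i^*,0)
\]
are one dimensional. We call them the \emph{lines} of the triangle and give them the multiplier $d_i$. They include the fundamental arcs along all three sides. A \emph{decorated triangulation} is an ideal triangulation with a decoration of each triangle.
\end{definition}

The corresponding line for the dual group has the same corner weights divided by $d_i$. We recall two results, one classical and one quantum.

\begin{theorem}[{\cite[Section 5]{GS}}; see also \cite{SW}]\label{thm:GS}
Let $S$ be a polygon or $(\Sigma,p,p')$. For each decorated triangulation, suitable generators of the classical lines form a cluster on the moduli space of twisted $\Gs$-local systems on $S$ with decorated flags at the marked points. The variables on $\partial S$ are frozen.
\begin{enumerate}[(a)]
\item The exchange matrix is a sum of contributions from the triangles. The monomials $x^{y_k}$ have weight zero at each marked point. They are birational coordinates on the space of local systems for the adjoint group with flags at the marked points.
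\item Two decorated triangulations that differ inside a quadrilateral are related by a sequence of mutations at its interior indices. The sequence does not depend on $S$.
\item The construction is equivariant under the mapping class group.
\item Triangulate the quadrilateral $1234$ by the diagonal $13$, with apexes opposite to the sides $12$ and $34$. Setting the variables on these two sides equal to $1$ gives a seed of \cite{BFZ} for the open double Bruhat cell of $\Gs$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{BZ,GY,QY}]\label{thm:GY}
The quantum minors $\Delta_{\gamma_j,\delta_j}$ attached to a double reduced word for $(w_0,w_0)$ form a seed with the exchange matrix of \cite{BFZ}, and with
\[
2\Omega(e_j,e_k)=\pm\big((\gamma_j,\gamma_k)-(\delta_j,\delta_k)\big)\qquad(j>k).
\]
Its upper cluster algebra is the quantized coordinate ring $\cO_q(\Gs)$ with the frozen minors inverted.
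\end{theorem}

If necessary we negate all exchange matrices, so that the sign in \eqref{eq:compatible} is as written.

\begin{proposition}\label{prop:quad}
For each decorated triangulation of the quadrilateral, suitable generators of its lines form a seed in $\cP_4$ that reduces to the classical seed. These seeds are related by the sequences of Theorem \ref{thm:GS}(b). Moreover:
\begin{enumerate}[(a)]
\item $\cP_4$ lies in their upper cluster algebra and contains all their cluster variables;
\item $\cP_3$ lies in the quantum torus generated by the variables of any decorated triangle;
\item the same sequences relate the corresponding seeds of $\widetilde\cP_4$, and corresponding seeds are dual.
\end{enumerate}
\end{proposition}

\begin{proof}
Define $\theta:\cP_4\to\cO_q(\Gs)$ by
\[
\theta(\phi)(u)=\phi\big(\xi^-_{\lambda_1}\otimes\xi^+_{\lambda_2}\otimes u(\xi^+_{\lambda_3}\otimes\xi^-_{\lambda_4})\big),\qquad u\in U_q(\g).
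\]
Apply Lemma \ref{lem:ev} to the last two corners, and its mirror image to the first two. We find that $\theta$ is surjective, is injective on each graded piece, and is multiplicative up to a power of $q$. The exponent is a sum of inner products of the weights of extremal states. The variables on the sides $12$ and $34$ go to nonzero scalars. Once they are inverted, $\cP_4$ is therefore a Laurent polynomial extension of $\cO_q(\Gs)$, twisted by a bicharacter of the grading.

Let $c_0$ be the triangulation in Theorem \ref{thm:GS}(d). The map $\theta$ sends its lines to those of the quantum minors. The exchange monomials have weight zero, so the twist does not affect them. By Theorem \ref{thm:GY}, suitable generators form a seed that reduces to the classical one, and its upper cluster algebra is $\cP_4$ with all side variables inverted. This seed is dual to its counterpart in $\widetilde\cP_4$. Indeed, every weight of $x_j$ in the formula for $\Omega$ is divided by $d_j$, the Cartan matrix entering the exchange matrix is transposed, and the coefficients of $y_k$ on the sides $12$ and $34$ are determined by the condition that it have weight zero.

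Let $z$ be a cluster variable. Then $mz\in\cP_4$ for a monomial $m$ in the mutable variables of $c_0$, and also $m'z\in\cP_4$ for a monomial $m'$ in the side variables. The ring $\cP_4$ modulo $h$ is factorial, being the ring of invariants of $\Gs$ in a factorial ring. Inspection of corner weights shows that a side variable $s$ is irreducible there and divides no mutable variable of $c_0$. Also $s$ commutes with each homogeneous element up to a power of $q$. Over $\C[[h]]$, the quotient $\cP_4/s\cP_4$ thus has free graded pieces, and multiplication by $m$ on it is injective, since this holds modulo $h$. We can therefore cancel the factors of $m'$ one at a time, and $z\in\cP_4$. This proves (a).

Now run a sequence from Theorem \ref{thm:GS}(b), starting at $c_0$. The final variables lie in $\cP_4$ and have the same weights as their classical limits, so they span the required lines. Run the same sequence in $\widetilde\cP_4$. Since $\tilde v_k=v_k/d_k$, the weights of $\tilde x_j$ remain those of $x_j$ divided by $d_j$ (compare \cite{ILe}). So these variables also end in the required lines. Classically, proportional cluster variables are equal, and a cluster determines its seed \cite{GSV}. This proves the first two assertions and (c).

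For (b), regard $\cP_3$ as a subalgebra of $\cP_4$. If the Laurent expansion of some $\phi\in\cP_3$ involved a variable outside the triangle, then the products of powers of $\phi$ with monomials in the triangle variables would be linearly independent. This is impossible, since the graded pieces of $\cP_3$ have their classical dimensions, so that its degree of growth is the number of triangle variables.
\end{proof}

\section{Webs on a Heegaard Surface}\label{sec:surface}

In this section we assemble the seeds of the previous section on $\Sigma$ and compute the pairing between the lattices of $G$ and $\tG$.

Fix a spin structure on $\Sigma$. It identifies twisted local systems with ordinary ones, equivariantly under the mapping classes that preserve it. The locus where the variables along the gate equal $1$ is then $\Hom(\pi_1\Sigma,\Gs)$. We omit these variables from now on, which leaves $2n$.

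For a decorated triangulation $c$, choose $x_j\in A$ spanning the images of its lines and reducing to the functions of Theorem \ref{thm:GS}. They commute up to powers of $q$, by Proposition \ref{prop:quad} and \eqref{eq:commute}. Their ordered monomials are linearly independent, since this holds modulo $h$. We obtain a form $\Omega$ on $\Lambda=\Z^{2n}$ and a quantum torus $\T_c$, and we take the $y_k$ from Theorem \ref{thm:GS}.

Each mutable index $k$ is interior to a quadrilateral $\Pi$ of $c$, and $y_k$ comes from a vector with weight zero at all four corners. On the variables of $\Pi$, the form $\Omega$ differs from that of $\cP_4$ by a bilinear form in the corner weights. The pairing with any other variable is linear in those weights, by \eqref{eq:commute}. Hence \eqref{eq:compatible} holds and $c$ is a seed. The same formulas show that it is dual to the corresponding seed for $\tA$.

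\begin{lemma}\label{lem:cut}
For every $a\in A$ there is a monomial $m$ in the edge variables of $c$ such that $ma$ is a linear combination of products of elements $\iota_\tau(\phi)$, where $\tau$ is a triangle of $c$ and $\phi\in\cP_3$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:ev} we may assume that $a$ is an extremal web. Suppose that the strands of $a$ crossing a given interior edge have total color $V$. Multiply by that edge colored by a very dominant $\lambda$; up to a scalar, this is a monomial in its variables. A neighborhood of the edge in $\Sigma\times[0,1]$ is a ball. Swing the strands that leave on its right underneath to its left. This identifies the skein module of the ball with $\Hom(V_\lambda\otimes V_{\lambda^*},V\otimes V^*)$.

By Lemma \ref{lem:ev}, this space is $\bigoplus_\nu V[\nu]\otimes V^*[-\nu]$, and it is spanned by Cartan products of a morphism to $V$ with a morphism to $V^*$. Undoing the swing moves only the lower factor. The two factors can then be drawn on opposite sides of the edge. Their ends separate, because $\xi^\pm_{\mu+\mu'}=\xi_\mu^\pm\otimes\xi_{\mu'}^\pm$. We have removed all crossings with this edge and created none with other edges. Repeat for each edge.
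\end{proof}

\begin{lemma}\label{lem:degree}
The degree map $\Lambda\to\Gamma$ is surjective, and its kernel is spanned by the $y_k$.
\end{lemma}

\begin{proof}
We work modulo $h$. Every degree occurs among functions on $\Gs^{2g}$, and the homogeneous functions $x_j$ generate the function field. So the map is surjective. Each $y_k$ has degree zero, since it has weight zero at the corners of a quadrilateral. Conversely, a monomial of degree zero is invariant under conjugation by the maximal torus and under multiplication by the center of $\Gs^{2g}$. By Theorem \ref{thm:GS}(a) it is a rational function of the $x^{y_k}$, and hence a monomial in them.
\end{proof}

A character $t$ of $Q$ acts on $A$ through the weight grading.

\begin{theorem}\label{thm:cluster}
The variables of a fixed decorated triangulation $c$ can be normalized so that the following hold.
\begin{enumerate}[(a)]
\item $A$ lies in the upper cluster algebra $\cU$ of $c$.
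\item Every decorated triangulation gives, after rescaling its variables, a seed of $\cU$. It and the corresponding seed of $\widetilde\cU$ are reached from $c$ by the same mutations.
\item If a mapping class $\varphi$ preserves the spin structure, then for some character $t$ of $Q$ the automorphism $\varphi t$ of $A$ carries the seed $c$ to the seed $\varphi(c)$ of part (b).
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:cut} and Proposition \ref{prop:quad}(b), every element of the domain $A$ becomes a polynomial in the $x_j$ after multiplication by a monomial. Thus $A\subset\T_c$ \cite[Proposition 2.2]{LY}.

Let $k$ be interior to $\Pi$. The map $\iota_\Pi$ sends the mutated variable of $\cP_4$ to a multiple of
\begin{equation}\label{eq:binomial}
x^\lambda+\kappa_kx^{\lambda+y_k},
\end{equation}
where $e_k$ has coefficient $-1$ in $\lambda$. Modulo $h$, the map $\iota_\Pi$ is pullback from the quadrilateral, up to a character of the corner weights. So $\kappa_k\in1+h\C[[h]]$. This group is divisible, and the $y_k$ are linearly independent by \eqref{eq:compatible}. We can therefore rescale the $x_j$ by elements of it so that every $\kappa_k$ is $1$. Then $\iota_\Pi(\cP_4)$ lies in the torus mutated at $k$, by Proposition \ref{prop:quad}(a). The images of the other triangles do not involve $x_k$, by Proposition \ref{prop:quad}(b). Lemma \ref{lem:cut} shows that $A$ lies in the mutated torus, provided we apply its proof only to the edges other than the diagonal of $\Pi$. This proves (a).

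For (b), any two decorated triangulations are joined by changes inside quadrilaterals. Given such a change in $\Pi$, run its mutation sequence in $\cP_4$ and in $\cU$. We claim that each variable in $\cU$ is proportional to the image of the corresponding variable of $\cP_4$, times a Laurent monomial in the sides of $\Pi$. (We allow such monomials because two sides may be the same edge of $\Sigma$.) Suppose this holds before a mutation. The interior exchange monomials correspond up to scalars, as one sees modulo $h$. So the image of the new variable has the form \eqref{eq:binomial}. It lies in $A\subset\cU$, and the claim follows from \eqref{eq:test}.

The side monomials can be read off modulo $h$, so they are trivial at the end of the sequence by Theorem \ref{thm:GS}(b). For the dual group, their exponents are obtained by dividing by the multipliers, so they are trivial as well. With Proposition \ref{prop:quad}(c), this proves (b).

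For (c), compare the image of the seed $c$ under $\varphi$ with the seed $\varphi(c)$ of part (b). They agree modulo $h$ by Theorem \ref{thm:GS}(c), so they differ by a character of $\Lambda$ with values in $1+h\C[[h]]$. Both upper cluster algebras contain $A$. Applying \eqref{eq:test} to the elements \eqref{eq:binomial} shows that the character is trivial on each $y_k$. It factors through $\Gamma$ by Lemma \ref{lem:degree}, and then through $Q$ because $1+h\C[[h]]$ is torsion free.
\end{proof}

Let $\Lambda_G\subset\Lambda$ consist of the vectors with class in $H_1(\Sigma;X/Q)$, and let $\Lambda_G^0$ be its part of weight zero. We regard $\tL$ as a lattice in $\Lambda\otimes\R$, as in the definition of dual seeds. The next proposition is where the global forms $G$ and $\tG$ are matched.

\begin{proposition}\label{prop:pairing}
For the seed of any decorated triangulation:
\begin{enumerate}[(a)]
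\item $\Omega$ is nondegenerate;
\item there is a bicharacter $\sigma$ of $Q\times\widetilde Q$, independent of the seed, such that $e^{2\pi i\Omega(\lambda,\mu)}=\sigma(\wt\lambda,\wt\mu)$ for $\lambda\in\Lambda_G$ and $\mu\in\tL_{\tG}$;
\item $\Omega$ induces a surjection $\tL_{\tG}\to\Hom(\Lambda_G^0,\Z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $x_j$ be an edge from $p$ to $p'$ whose ends have weights $\varpi_i$ and $-\varpi_i$. By \eqref{eq:commute},
\begin{equation}\label{eq:between}
\Omega(e_j,\tilde e_k)=\pm\Big(\varpi_i,\sum_a\wt a\Big),
\end{equation}
where $a$ runs over the ends of $\tilde x_k$ lying between the two ends of the edge.

A vector in the kernel of $\Omega$ has no mutable coordinates, by \eqref{eq:compatible}. For the frozen variables, \eqref{eq:between} gives $\Omega(e_j,\mu)=\pm(\varpi_i,\wt\mu)$, and these functionals are independent. This proves (a).

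By \eqref{eq:compatible} and Lemma \ref{lem:degree}, the pairing $\Lambda\times\tL\to\R/\Z$ factors through $\Gamma\times\widetilde\Gamma$. The induced pairing is unchanged by mutation. The weight zero part of $\Gamma$ is generated by the degrees of arcs from $p$ to $p'$, and each arc lies in some triangulation. Close up such an arc along the gate. The resulting loop meets $\tilde x_k$ exactly at the ends appearing in \eqref{eq:between}. Hence
\[
\Omega(\lambda,\mu)\equiv\pm[\lambda]\cdot[\mu]\pmod\Z\qquad\text{if }\wt\lambda=0,
\]
where we use the intersection form with coefficients paired by $(\ ,\ )$. The same holds if $\wt\mu=0$, by symmetry. The groups $H_1(\Sigma;X/Q)$ and $H_1(\Sigma;\widetilde X/\widetilde Q)$ are exact annihilators of each other, which gives (b).

Given $f\in\Hom(\Lambda_G^0,\Z)$, put $\mu=\sum_kf(y_k)\tilde e_k$. Then $\Omega(\cdot,\mu)$ agrees with $f$ on the $y_k$, which span a subgroup of finite index, and so on all of $\Lambda_G^0$. In particular, $[\mu]$ annihilates $H_1(\Sigma;X/Q)$. Thus $\mu\in\tL_{\tG}$, which proves (c).
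\end{proof}

\section{Real Powers and Transparency}

In this section we make $A$ and $\tA$ act on one space. Choose $b>0$ such that
\[
q=e^{\pi ib^2}\qquad\text{and}\qquad\tilde q=e^{\pi i/b^2}
\]
are both transcendental. This excludes only countably many $b$, and it makes $b^2$ irrational.

Fix a pair of dual seeds, both denoted by $c$. Let $\cH$ be the Schr\"odinger representation of $(\Lambda\otimes\R,\Omega)$, with self-adjoint generators satisfying $[\hat v,\hat w]=i\Omega(v,w)/2\pi$. Put $W(v)=e^{2\pi\hat v}$. Let $\cS$ be the common domain of all $W(v)$, with the seminorms $\|W(v)f\|$. It is a core for each of them. In any Darboux coordinates, $\cH=L^2(\R^n)$, and $\cS$ is the Fr\'echet space of entire functions that decay faster than every exponential on each tube $|\operatorname{Im}z|\leq s$. The $W(v)$ act on $\cS$ and on its continuous antidual $\cS^*\supset\cH$.

Since $W(v)W(w)=e^{\pi i\Omega(v,w)}W(v+w)$, the assignments
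\[
x^\lambda\mapsto W(b\lambda),\qquad\tilde x^\mu\mapsto W(\mu/b)
\]
represent the two quantum tori. We have
\begin{equation}\label{eq:transparent}
\tilde x_j=x_j^{1/(b^2d_j)},\qquad x^\lambda\tilde x^\mu=e^{2\pi i\Omega(\lambda,\mu)}\,\tilde x^\mu x^\lambda.
\end{equation}
Thus the dual variables are real powers of the original ones. By Proposition \ref{prop:pairing}(b), elements of $\tA_{\tG}$ pass through elements of $A_G$ at the cost of a phase that depends only on the states. This is the form of transparency that we use. The space $\cS$ depends on the seed, so we enlarge it.

\begin{definition}
Let $*$ be the antilinear anti-involution that fixes all $x^\lambda$ and $\tilde x^\mu$. Let $B\subset\T_c$ and $\widetilde B\subset\widetilde\T_c$ be $*$-stable subalgebras, graded by $\Gamma$ and $\widetilde\Gamma$, that contain the variables of $c$. Their products span an algebra $\cB=B\widetilde B$ of operators on $\cS^*$. Put
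\[
\cF(\cB)=\{f\in\cH: af\in\cH\text{ for all }a\in\cB\},
\]
with the seminorms $\|af\|$. Let $\cD(\cB)$ be its continuous antidual, with the action $(ad)(f)=d(a^*f)$.
\end{definition}

The pair $\cU,\widetilde\cU$ satisfies these conditions. For the pair of full tori we get $\cF=\cS$ and $\cD=\cS^*$. To see this, regularize $f$ by $\prod_je^{-\varepsilon\hat e_j^2}$ and use the fact that $\log\|W(v)f\|$ is convex in $v$ for $f\in\cS$.

The powers of a monomial $x$ form an Ore set in every subalgebra of $\T_c$ that contains $x$. Indeed, any $a$ is a finite sum of eigenvectors for conjugation by $x$. So $a$ is killed by a product of operators $a\mapsto xa-\kappa ax$ with $\kappa\neq0$, and expanding the product gives both Ore conditions. The eigencomponents of $a$ lie in the localized subalgebra.

\begin{lemma}\label{lem:loc}
Let $x=x_j$ and $\tilde x=\tilde x_j$, and put $\cB'=B[x^{-1}]\widetilde B[\tilde x^{-1}]$. Restriction of functionals induces isomorphisms
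\[
\cD(\cB)[x^{-1}]\cong\cD(\cB')\cong\cD(\cB)[\tilde x^{-1}].
\]
\end{lemma}

\begin{proof}
Both $x$ and $\tilde x$ act invertibly on $\cD(\cB')$. We must show that each element of the kernel or cokernel of restriction is killed by a power of $x$ and by a power of $\tilde x$. Write $x=e^\eta$, so that all these powers have the form $e^{u\eta}$ with $u>0$.

By taking eigencomponents and clearing denominators, we can write any $a\in\cB'$ as a finite sum $\sum_se^{-C\eta}a_s$. Here $C\geq0$, the indices $s$ are real, and $a_s\in\cB$ satisfies $a_s\eta=(\eta+is)a_s$. For $\psi(\eta)=e^{u\eta-\varepsilon\eta^2}$ and $f\in\cF(\cB)$, we get
\begin{equation}\label{eq:shift}
a\,\psi(\eta)f=\sum_s\psi(\eta+is)\,e^{-C\eta}\,a_sf.
\end{equation}
Each $a_sf$ lies in $\cF(\cB)$, and hence in the domain of every positive real power of $x$.

Take $\varepsilon=0$ and $u\geq C$. Then \eqref{eq:shift} shows that $\|ae^{u\eta}f\|$ is a continuous seminorm on $\cF(\cB)$. An element $d'\in\cD(\cB')$ is bounded by finitely many seminorms. So for large $u$ the functional $e^{u\eta}d'$ extends to $\cF(\cB)$, by the Hahn--Banach theorem. This treats the cokernel.

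For $\varepsilon>0$, equation \eqref{eq:shift} shows that $\psi(\eta)f\in\cF(\cB')$. If $u\geq C$, it also shows that $a\psi(\eta)f\to ae^{u\eta}f$ in $\cH$ as $\varepsilon\to0$, by dominated convergence. Thus if $d\in\cD(\cB)$ vanishes on $\cF(\cB')$, then $e^{u\eta}d=0$ for large $u$. This treats the kernel.
\end{proof}

We recall some properties of Faddeev's quantum dilogarithm $\Phi=\Phi_\beta$, for $\beta>0$ \cite{Fad,FKV}. It is meromorphic, with $|\Phi|=1$ on $\R$. Its poles lie in $i[\rho,\infty)$ and its zeros in $-i[\rho,\infty)$, where $\rho=(\beta+\beta^{-1})/2$. Both $\Phi^{\pm1}$ grow at most exponentially at the ends of each horizontal strip. Finally,
\begin{equation}\label{eq:dilog}
\Phi(z)=\big(1+e^{2\pi\beta'(z+i\beta'/2)}\big)\Phi(z+i\beta'),\qquad\beta'\in\{\beta,\beta^{-1}\}.
\end{equation}

\begin{lemma}\label{lem:core}
Suppose that $\Omega(y,v)=\mp1$ and $\beta'\in\{\beta,\beta^{-1}\}$. The self-adjoint operator $\Phi(\hat y)^{\pm1}W(\beta'v)\Phi(\hat y)^{\mp1}$ restricts to $W(\beta'v)+W(\beta'(v+y))$ on $\cS$. If $\beta'<1$, then $\cS$ is a core for it.
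\end{lemma}

\begin{proof}
The two cases are complex conjugate, so take the upper signs. Choose coordinates in which $\hat y=z_1$ and $W(\beta'v)$ shifts $z_1$ by $i\beta'$. For $f\in\cS$, the function $\Phi^{-1}f$ is holomorphic and rapidly decreasing on strips in $\operatorname{Im}z_1\geq0$. So it lies in the domain of the shift, and \eqref{eq:dilog} gives the formula.

The space $\Phi\cS$ is a core. If $\beta'<1$, then $\beta'<\rho$. So each element of $\Phi\cS$ is holomorphic and rapidly decreasing on $0\leq\operatorname{Im}z_1\leq\beta'$, and the operator acts on it by the same formula. Its convolutions with narrow Gaussians in $z_1$ lie in $\cS$. They converge to it on both boundary lines, in every exponentially weighted $L^2$ norm, and hence in the graph norm.
\end{proof}

\begin{proposition}\label{prop:invariant}
Up to isomorphism, the topological module $\cF(\cU\widetilde\cU)$ is unchanged when both seeds are mutated at $k$.
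\end{proposition}

\begin{proof}
Put $\beta=b\sqrt{d_k}$ and $\Phi=\Phi_\beta(\hat y_k/\sqrt{d_k})$. Represent the new seed $c'$ on the same Hilbert space by the operators $\Phi W(v)\Phi^{-1}$, with $v_k$ in place of $e_k$. For $j\neq k$ the self-adjoint operators $x_j$ and $\tilde x_j$ do not change, by \eqref{eq:compatible}. Write $\cF_c$ and $\cF_{c'}$ for the two spaces.

Since $b^2$ is irrational, $\beta\neq1$. By symmetry between the two groups, assume $\beta<1$. By Lemma \ref{lem:core}, the space $\cS$ is a core for $Y=\Phi W(bv_k)\Phi^{-1}$, which agrees with $x_k'$ on it. Hence $\cF_c$ lies in the domain of $Y$, and $x_k'$ acts on $\cF_c$ as $Y$. As $\cF_c$ is stable under $x_k'$, it lies in the domain of every positive power of $Y$. The power $Y^{1/\beta^2}$ agrees with $\tilde x_k'$ on $\cS$ by Lemma \ref{lem:core}. Pairing with $\cS$ shows that it also does so on $\cF_c$.

So the inclusion of $\cF_c$ in $(\Phi\cS)^*$ commutes with all the variables of $c'$, for both groups. These act invertibly on $(\Phi\cS)^*$. Every element of $\cU$ or $\widetilde\cU$ becomes a polynomial in them after multiplication by a monomial. Therefore the inclusion commutes with $\cU$ and $\widetilde\cU$, and $\cF_c\subset\cF_{c'}$ with the same action. The reverse inclusion follows in the same way, using the other sign in Lemma \ref{lem:core} and $e_k$ in place of $v_k$.
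\end{proof}

\begin{theorem}\label{thm:D}
The space $\cD=\cD(\cU\widetilde\cU)$ is a left module over $A_G$ and over $\tA_{\tG}$, with the following properties.
\begin{enumerate}[(a)]
\item Weight vectors satisfy $a\tilde a=\sigma(\wt a,\wt\tilde a)\,\tilde aa$ on $\cD$.
\item If $x$ is a variable of any decorated triangulation, then $\cD[x^{-1}]=\cD[\tilde x^{-1}]$.
\item Inverting all variables of a decorated triangulation gives the space $\cS^*$ of its seed.
\item If $\varphi$ preserves the spin structure, then $\cD$ is isomorphic to its pullback along $(\varphi t,\varphi\tilde t)$, for some characters $t$ of $Q$ and $\tilde t$ of $\widetilde Q$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) is \eqref{eq:transparent} together with Proposition \ref{prop:pairing}(b). By Theorem \ref{thm:cluster}(b) and Proposition \ref{prop:invariant}, we may construct $\cD$ from any decorated triangulation. Then (b) and (c) follow from Lemma \ref{lem:loc}, applied once or repeatedly. Part (d) follows from Theorem \ref{thm:cluster}(c) and the uniqueness of the Schr\"odinger representation.
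\end{proof}

A variable need not lie in $A_G$, but its $|P/Q|$th power does. For $A_G$-modules, statements about inverting a variable, or about its bijectivity or local nilpotence, refer to that power.

\section{Handlebody Modules}\label{sec:handle}

In this section we characterize the skein module of a handlebody by properties that can be detected through localization. Assume that $g$ is even. Fix $H$ and loops $l_j,m_j$ as in Proposition \ref{prop:GJS}, and drop $H$ from the notation.

\begin{lemma}\label{lem:mirror}
There is a decorated triangulation $c_H$, depending only on $H$ and the Weyl group, whose variables act injectively on $N$ and $N^r$. The localizations of $N_G$ and $N_G^r$ at these variables are induced from characters of a saturated isotropic sublattice $L_G\subset\Lambda_G^0$ of rank $n$. They are simple and have only scalar endomorphisms.
\end{lemma}

\begin{proof}
Write $H=S\times[0,1]$, where $S$ has genus $g/2$ and one boundary circle. Center the removed disk on $\partial S\times\{1/2\}$. The reflection of the interval acts on $\Sigma$. We arrange that it fixes an arc from $p$ to $p'$ and exchanges the two boundary edges. Choose a decorated triangulation of the half containing the gate, and reflect it. Exchanging the first two corners in Definition \ref{def:lines} replaces $\gamma$ by $w_0\gamma$, and the weights so obtained again come from a reduced word. So we get a decorated triangulation in which each variable $x_j$ has a mirror image $x_{\bar\jmath}$ with the same corner weights.

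Modulo $h$, the variables act on $N$ by their restrictions to $\Hom(\pi_1H,\Gs)$. These are cluster coordinates for $S$, up to scalars, so they are nonzero. This gives injectivity.

The webs $x_j$ and $x_{\bar\jmath}$ lie in one ball in $H$, a thickened triangle, and they leave it at its corners with the same colors. The skein module of this ball is one dimensional. Braiding or twisting the ends at $p$, or those at $p'$, multiplies an extremal state by a scalar. Hence $x_{\bar\jmath}\varnothing$ is proportional to $x_j\varnothing$.

Let $L$ be spanned by the vectors $e_{\bar\jmath}-e_j$, where $j$ is in the first half and not on the fixed arc. For $j$ on the gate we put $e_j=0$. Then $L$ is saturated, has rank $n$, and has weight zero. In the localization, $\varnothing$ is a nonzero eigenvector for every $x^\lambda$ with $\lambda\in L$, so $L$ is isotropic. Put $L_G=L\cap\Lambda_G$. Since $\Omega$ is nondegenerate, a module induced from a character of $L_G$ is a sum of distinct one-dimensional eigenspaces, permuted transitively by $\Lambda_G$. So it is simple with scalar endomorphisms. The localization of the cyclic module $N_G$ is a nonzero quotient of it. The proof for $N_G^r$ is the same.
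\end{proof}

Recall that $\cO$ is the part of $U_q(\g)$ on which the adjoint action is locally finite \cite[Section 7.1]{Jos}. The loop $\mathsf k_\lambda$ with state $\xi_\lambda^+\otimes\xi_{\lambda^*}^-$, scaled to have counit $1$, is the Cartan element $K_{\pm2\lambda}$, with a sign fixed by conventions. Put
\[
\mathsf k_i=\mathsf k_{\varpi_i},\qquad\mathsf e_i=E_i\cdot\mathsf k_i,\qquad\mathsf f_i=F_i\cdot\mathsf k_i,
\]
where $E_i$ and $F_i$ act on the state. Up to scalars and Cartan factors, $\mathsf e_i$ and $\mathsf f_i$ are the Chevalley generators. The algebra $U_q(\g)$ is obtained from $\cO$ by inverting the $\mathsf k_i$ and adjoining their square roots.

On the loop $m_j$, each of $\mathsf k_i,\mathsf e_i,\mathsf f_i$ is proportional to a variable of a decorated triangulation. Indeed, one of its ends has a highest or lowest state, and the other has a state of some extremal weight $\gamma$. Take the triangle that has its apex at the first end, runs along $m_j$, and has the gate as its opposite side. Choose a reduced word in which $\gamma$ occurs, and apply Lemma \ref{lem:ev} at the gate. The corresponding dual variables are $\tilde{\mathsf k}_i,\tilde{\mathsf e}_i,\tilde{\mathsf f}_i$ on the same loop.

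\begin{definition}
An $A_G$-module is \emph{integrable} if, on every $m_j$, the elements $\mathsf k_i$ act bijectively and the elements $\mathsf e_i,\mathsf f_i$ act locally nilpotently.

For $\chi\in H_1(H;P/X)$, let $N_\chi$ be the corresponding graded piece of $N$, so that $N_0=N_G$. A character $z$ of $H_1(\Sigma;P/Q)$ is an automorphism of $A$. We write $N^z$ and $N_\chi^z$ for the twisted modules.
\end{definition}

Call a vector of an $A$-module a \emph{vacuum} for $m_j$ if $\mathsf M=1$ on it. The vacuums for $m_j$ are preserved by the other handles. This follows from the braided tensor product decomposition, since the kernel of the counit is a $U_q(\g)$-submodule of $\cO$. We will also use that, for an $\cO$-module $T$, the matrix $R_{21}\mathsf M_1R_{12}$ gives the tensor product action of $\cO$ on $V\otimes T$.

\begin{lemma}\label{lem:integrable}
The modules $N$ and $N^r$ are integrable. Under $m_j$, the module $N_\chi$ is a sum of modules $V_\mu$ with $\mu\equiv\pm\chi_j\pmod X$. Here $\chi_j$ is the coefficient of $l_j$ in $\chi$, and the sign is fixed by conventions.
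\end{lemma}

\begin{proof}
The module $N$ is spanned by the entries of the matrices $\mathsf L$ of $l_j$, applied to vacuums $w$ for $m_j$. By \eqref{eq:handle}, the vector $\mathsf L(v\otimes w)\in V\otimes N$ is invariant for each $v\in V$. So its components span a quotient of $V^*$. For $N^r$, use $\mathsf L^{-1}$ in place of $\mathsf L$.
\end{proof}

\begin{proposition}\label{prop:contains}
Every nonzero integrable $A_G$-module contains some $N_\chi^z$. In particular, its localization at the variables of $c_H$ is nonzero.
\end{proposition}

\begin{proof}
First let $T\neq0$ be an integrable $A$-module, and consider the action of $m_1$. Induce it to $U_q(\g)$. The $E_i$ and $F_i$ act locally nilpotently on the result. By the usual $\mathfrak{sl}_2$ calculation, the Cartan elements then act semisimply. So the induced module is a sum of finite-dimensional simple modules \cite{Lus}. It follows that $T$ is a sum of $\cO$-modules $V_\mu$ twisted by characters of $P/Q$. After twisting $T$ by some $z$, we may assume that it contains an untwisted $V_\mu$.

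Take $V=V_\mu^*$, so that $V\otimes T$ has a nonzero invariant vector. By \eqref{eq:handle}, applying $\mathsf L^{-1}$ gives a nonzero vector on which $R_{21}\mathsf M_1R_{21}^{-1}=1$. The matrix $R_{21}$ is triangular for the weight filtration of $V$, and its diagonal blocks are invertible. Hence the leading term of this vector gives a nonzero vacuum for $m_1$ in $T$. Repeat the argument for $m_2$ on the space of these vacuums, and so on. By Proposition \ref{prop:GJS}(b), we obtain a nonzero map $N^z\to T$ for some $z$.

Next we show that each $N_\chi$ is simple. By Lemma \ref{lem:integrable}, the argument above applies to any nonzero submodule of $N$ without twisting. So the submodule contains the image of a nonzero endomorphism of $N$. This is a scalar by Lemma \ref{lem:mirror}, and thus $N$ is simple. Therefore $N_\chi$ is simple over the part of $A$ whose classes vanish in $H_1(H;P/X)$. That part lies in the algebra generated by $A_G$ and the elements $\mathsf k_i^{\pm1}$ on the $m_j$. These act diagonalizably on $N$, with eigenvalues that are rational powers of $q$. So they have the same eigenspaces as their powers in $A_G$, and they preserve every $A_G$-submodule. Hence $N_\chi$ is simple over $A_G$.

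Finally, let $T\neq0$ be an integrable $A_G$-module. Then $A\otimes_{A_G}T$ is integrable, because induction commutes with inverting a variable. So it contains some $N^z$. The grading of $A$ by $H_1(\Sigma;P/X)$ is strong, since the matrices of all the loops are invertible. Hence the projection of $N^z$ to the degree zero summand $T$ is nonzero. It is injective on some $N_\chi^z$, by simplicity. The last assertion follows from Lemma \ref{lem:mirror}.
\end{proof}

\begin{lemma}\label{lem:twist}
Suppose that the spin structure extends over $H$. If $N_\chi^z$ is isomorphic to its pullback under every mapping class that extends over $H$ and preserves the spin structure, then $N_\chi^z\cong N_G$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:integrable}, the joint eigenvalues on $N_\chi^z$ of the elements $\mathsf k_\lambda$ on $m_j$, for $\lambda\in X$, are
\[
z(m_j\otimes\lambda)^{\pm1}q^{2(\lambda,\nu)},\qquad\nu\equiv\pm\chi_j\pmod X,
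\]
with signs fixed by conventions. Since $q$ is transcendental, the isomorphism class of the module determines $\chi$ and the restriction $z_0$ of $z$ to the classes $m_j\otimes\lambda$. Both $\chi$ and $z_0$ are elements of $H_1(H;\Z)$ tensored with a finite abelian group, and mapping classes of $H$ act on them in the natural way.

The mapping classes of $H$ surject onto $\mathrm{GL}(H_1(H;\Z))=\mathrm{GL}_g(\Z)$. The twists along the $m_j$ lie in the kernel, and they generate a group that is transitive on the spin structures of $H$. So the stabilizer of our spin structure still surjects. As $g\geq2$, invariance under the elementary matrices forces $\chi=0$ and $z_0=1$. The restriction of $z$ to $H_1(\Sigma;X/Q)$ then factors through $H_1(H;X/Q)$. This group grades $N_G$, so $N_G^z\cong N_G$.
\end{proof}

\section{Langlands Duality for Closed 3-Manifolds}

In this section we compute the effect of $\cD$ on a handlebody and deduce the main theorem. We begin with a lemma on generalized functions.

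\begin{lemma}\label{lem:delta}
Let $\kappa_1,\dots,\kappa_n\in\C^\times$. The Koszul complex of the operators $e^{2\pi bz_j}-\kappa_j$ on $\cS^*$ has homology only in degree $n$. This homology has a basis of delta functions $\delta_\zeta$, indexed by the points $\zeta\in\C^n$ with $e^{2\pi b\zeta_j}=\kappa_j$ for all $j$.
\end{lemma}

\begin{proof}
Write $\cS_n$ for the space $\cS$ in $n$ variables. Let $u(z_1)=e^{2\pi bz_1}-\kappa$ with $\kappa\neq0$. We claim that restriction to the zeros of $u$ gives an exact sequence
\[
0\longrightarrow\cS_n\xrightarrow{\ u\ }\cS_n\longrightarrow\prod_{u(\zeta)=0}\cS_{n-1}\longrightarrow0.
\]
Each horizontal strip contains finitely many zeros, all simple, and $1/u$ is bounded away from them. This gives exactness in the middle. For surjectivity, consider
\[
g_\zeta(z_1)=e^{-(z_1-\zeta)^2-is(z_1-\zeta)}\,\frac{u(z_1)}{(z_1-\zeta)\,u'(\zeta)}\in\cS_1.
\]
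It equals $1$ at $\zeta$ and vanishes at the other zeros. If $s$ is large and has the sign of $\operatorname{Im}\zeta$, then $g_\zeta$ is as small as we like on $|\operatorname{Im}z_1|\leq|\operatorname{Im}\zeta|-1$, with any given exponential weight. Given functions $f_\zeta\in\cS_{n-1}$, we can therefore choose $s=s(\zeta)$ so that $\sum g_\zeta f_\zeta$ converges in $\cS_n$. This proves the claim.

The antidual of an exact sequence of Fr\'echet spaces is exact. So $e^{2\pi bz_1}-\kappa_1$ is surjective on $\cS_n^*$, with kernel $\bigoplus_\zeta\delta_\zeta\otimes\cS_{n-1}^*$. Now induct on $n$.
\end{proof}

Let $C_\bullet$ be a $Q$-graded free resolution of $N_G^r(H)$. By Theorem \ref{thm:D}(a), the formula
\[
\tilde a\,(w\otimes d)=\sigma(\wt w,\wt\tilde a)^{-1}\,w\otimes\tilde ad
\]
defines an action of $\tA_{\tG}$ on $C_\bullet\otimes_{A_G}\cD$, and so on its homology.

\begin{theorem}\label{thm:handlebody}
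Suppose that $g\geq2$ is even and that the spin structure extends over $H$. Then, as $\tA_{\tG}$-modules,
\[
\Tor_i^{A_G}\big(N_G^r(H),\cD\big)\cong
\begin{cases}
\tN_{\tG}(H),&i=n,\\
0,&i\neq n.
\end{cases}
\]
The same holds with the two groups exchanged.
\end{theorem}

\begin{proof}
Write $T_i$ for the left side. Let $x$ be a variable of any decorated triangulation. Ore localization is exact, so Theorem \ref{thm:D}(b) gives
\begin{equation}\label{eq:transfer}
T_i[\tilde x^{-1}]\cong\Tor_i^{A_G}\big(N_G^r,\cD[x^{-1}]\big)\cong\Tor_i^{A_G}\big(N_G^r[x^{-1}],\cD\big),
\end{equation}
compatibly with the maps from $T_i$. Thus if $x$ acts bijectively on $N_G^r$, then $\tilde x$ acts bijectively on $T_i$. If $x$ acts locally nilpotently, then so does $\tilde x$. Apply this to $\mathsf k_i,\mathsf e_i,\mathsf f_i$ on each $m_j$. By Lemma \ref{lem:integrable}, every $T_i$ is integrable.

Now invert all variables of $c_H$. Choose a basis $\lambda_1,\dots,\lambda_n$ of the lattice $L_G$ of Lemma \ref{lem:mirror}, and Darboux coordinates with $\hat\lambda_j=z_j$. By that lemma and Theorem \ref{thm:D}(c), the localization of $T_i$ is the homology of a Koszul complex as in Lemma \ref{lem:delta}. So it vanishes for $i\neq n$. For $i=n$ it has a basis $\delta_\zeta$, where $\zeta$ runs over a coset of $(i/b)\Z^n$.

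The monomial $\tilde x^\mu=W(\mu/b)$ translates $\zeta$ by $\pm(i/b)(\Omega(\lambda_j,\mu))_j$. Since $L_G$ is saturated in $\Lambda_G^0$, Proposition \ref{prop:pairing}(c) shows that these translations are transitive as $\mu$ runs over $\tL_{\tG}$. For some positive integer $s$, all $s\lambda_j$ lie in $\tL_{\tG}$. The monomials $\tilde x^{s\lambda_j}$ act on $\delta_\zeta$ by $e^{2\pi s\zeta_j/b}$. These eigenvalues separate the points $\zeta$, because $b^2$ is irrational. Hence the localization of $T_n$ is simple.

We apply Proposition \ref{prop:contains} to the dual group. It gives $T_i=0$ for $i\neq n$, and it shows that $T_n$ contains some $\tN_\chi^z$. The quotient is integrable and has zero localization, so it vanishes. Thus $T_n\cong\tN_\chi^z$.

Let $\varphi$ extend over $H$ and preserve the spin structure. The graded module $N_G^r$ is isomorphic to its pullback along $\varphi t$. By Theorem \ref{thm:D}(d), the module $T_n$ is isomorphic to its pullback along $\varphi\tilde t$. We may drop $\tilde t$, since $\tN_\chi^z$ is graded by weight. Lemma \ref{lem:twist} now gives $T_n\cong\tN_{\tG}$. The whole construction is symmetric under exchanging the two groups and replacing $b$ by $1/b$.
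\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be a connected complex semisimple group and let $M$ be a closed oriented 3-manifold. For all transcendental $q$ and $\tilde q$,
\[
\dim\Sk_{G,q}(M)=\dim\Sk_{\tG,\tilde q}(M).
\]
\end{theorem}

\begin{proof}
We may assume that $M$ is connected and that $q,\tilde q$ are the parameters chosen above. Take a Heegaard splitting of even genus $g\geq2$, with $H_1$ above and $H_2$ below. Choose a spin structure on $M$ and restrict it to $\Sigma$. It extends over both handlebodies.

Let $C_\bullet$ and $\widetilde C_\bullet$ be graded free resolutions of $N_G^r(H_1)$ and $\tN_{\tG}^r(H_2)$. Exchanging the first two factors, with the phase given by $\sigma$, is an isomorphism of double complexes
\[
C_\bullet\otimes_{A_G}\big(\widetilde C_\bullet\otimes_{\tA_{\tG}}\cD\big)\cong
\widetilde C_\bullet\otimes_{\tA_{\tG}}\big(C_\bullet\otimes_{A_G}\cD\big).
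\]
By Theorem \ref{thm:handlebody}, the two inner complexes have homology only in degree $n$, where it is $N_G(H_2)$ and $\tN_{\tG}(H_1)$ respectively. Computing the total homology in degree $n+i$ in both ways gives
\begin{equation}\label{eq:derived}
\Tor_i^{A_G}\big(N_G^r(H_1),N_G(H_2)\big)\cong
\Tor_i^{\tA_{\tG}}\big(\tN_{\tG}^r(H_2),\tN_{\tG}(H_1)\big).
\end{equation}
Take $i=0$ and apply Proposition \ref{prop:GJS}(c). The left side is $\Sk_{G,q}(M)$. The right side is the $\tG$-skein module of $M$ with its orientation reversed, which has the same dimension as $\Sk_{\tG,\tilde q}(M)$.
\end{proof}

\begin{remark}
The groups in \eqref{eq:derived} are the homology groups of the derived skein module proposed in \cite{GJS}. So for splittings of even genus $g\geq2$ the duality holds in every homological degree. We have not treated the refinement by gradings and twistings in \cite{Jor}, nor algebraic values of $q$.
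\end{remark}

\end{document}
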